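\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theoremint}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{OQ}{Open Question}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\cone{\mathcal C}
\def\lc{\mathrm{lc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}

\title{Bi-Lipschitz critical points of the Euler action}
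\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an $h$-principle for the incompressible Euler equations in Lagrangian form, $\partial_t^2u+\dv(\beta\cof Du)=0$, $\det Du=1$, on the torus $\T^n$, $n\ge2$. Every smooth volume preserving motion with constant total momentum is a uniform limit of bi-Lipschitz weak solutions with bounded pressure and prescribed local energy dissipation. The Lipschitz constant increases only by a dimensional factor. We also construct a fluid which starts from rest, moves with bounded deformation, and stops with every particle back in place. For an $L^2$-dense set of initial velocities we find infinitely many bi-Lipschitz solutions which conserve energy locally. In contrast, solutions which are also critical for inner variations of the labels are unique when the initial vorticity is bounded.
\end{abstract}

\maketitle

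\noindent{\sc MSC (2020): 35Q31, 35D30, 35B38, 35A02, 76B03.}

\section{Introduction}

The motion of an ideal fluid on $\T^n=\R^n/\mathbb Z^n$, $n\ge2$, is governed by the action
\begin{equation}\label{action}
\mathbb A(u)\doteq\frac12\int_0^T\!\!\int_{\T^n}|\partial_tu|^2\,dx\,dt,\qquad\text{under the constraint }\det Du=1,
\end{equation}
see \cite{ARN}. Here $u(t,x)$ is the position of the particle with label $x$, and $D$ is the spatial derivative. Outer variations, with a multiplier $\beta$ for the constraint, give the system
\begin{equation}\label{EL}
\partial_t^2u+\dv(\beta\cof Du)=0,\qquad\det Du=1.
\end{equation}
Its static part is the equation $\dv(\beta\cof Du)=0$, which Tione \cite{TIO} studied in connection with the degenerate polyconvex energies $\int g(\det Du)$. For planar Lipschitz maps that equation is rigid. By \cite[Theorem 3]{TIO}, $\beta$ is constant when $\det Du=1$. Guerra and Tione \cite{GT} then proved that all planar Lipschitz critical points of such energies have constant Jacobian, and they established the compactness asked for in \cite[Question 10]{KMS}. Smooth solutions of the full system \eqref{EL} are rigid as well. Multiplication by $Du^T$ gives
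\begin{equation}\label{weber}
\partial_t(Du^T\partial_tu)=\nabla\big(\tfrac12|\partial_tu|^2-\beta\big),
\end{equation}
which is Kelvin's circulation theorem. It implies, for instance, that a fluid at rest stays at rest. We show in this paper that, for Lipschitz solutions, inertia destroys this rigidity in every dimension $n\ge2$.

Let us fix the class of solutions. A \emph{flow} on an interval $I$ is a map $u:I\times\R^n\to\R^n$ such that $u(t,x)-x$ is $\mathbb Z^n$-periodic in $x$ and each $u(t,\cdot)$ is a homeomorphism with $\det Du=1$ a.e. It is \emph{bi-Lipschitz} if $u$ is Lipschitz in $(t,x)$ and the inverses $u(t,\cdot)^{-1}$ are uniformly Lipschitz. The velocity $v$ and the pressure $p$ are defined by $\partial_tu=v(t,u)$ and $\beta=p(t,u)$. For a bi-Lipschitz flow we have $\dv v=0$, and for $\psi=\phi(t,u)$ with $\phi$ Lipschitz and compactly supported in time,
\[
\iint\partial_tu\cdot\partial_t\psi+\beta\,\cof Du:D\psi\;dx\,dt=\iint v\cdot\partial_t\phi+v\otimes v:D\phi+p\dv\phi\;dy\,dt.
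\]
Hence, for bounded $\beta$, the weak form of \eqref{EL} is equivalent to that of the Euler equations
\begin{equation}\label{euler}
\partial_tv+\dv(v\otimes v)+\nabla p=0,\qquad\dv v=0.
\end{equation}
A \emph{Lagrangian solution} on $I$ is a bi-Lipschitz flow which solves \eqref{EL} weakly in the interior of $I$, with $\beta\in L^\infty$ and $v\in C(I;L^2)$. We say that it has \emph{dissipation} $d$ if, in the sense of distributions,
\begin{equation}\label{LE}
\partial_t\tfrac12|v|^2+\dv\big((\tfrac12|v|^2+p)v\big)=-d.
\end{equation}
The condition $d\ge0$ is the local energy inequality of \cite{DR}, and $d=0$ is local conservation of energy. Our main result is the following.

\begin{theoremint}\label{thm:h}
There is a constant $L=L(n)$ with the following property. Let $\bar u$ be a smooth flow on $[0,T]$ whose total momentum $\int_{\T^n}\partial_t\bar u\,dx$ is constant. Let $d\in C^\infty([0,T]\times\T^n)$ and $\delta>0$. Then there is a Lagrangian solution $u$ on $(0,T)$ with dissipation $d$ such that
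\[
\|u-\bar u\|_\infty\le\delta,\qquad u=\bar u\ \text{ at }t=0\text{ and }t=T,\qquad\|Du\|_\infty\le L\|D\bar u\|_\infty .
\]
\end{theoremint}

The assumption on the momentum is necessary, since it passes to uniform limits. It can be met by adding to $\bar u$ a translation which vanishes at $t=0$ and $t=T$. Thus the endpoints of any smooth flow are joined by a bi-Lipschitz weak geodesic of \eqref{action} which conserves energy locally. The same construction gives two results on the Cauchy problem.

\begin{theoremint}\label{thm:rest}
Let $E\in C^\infty(\R)$ be positive on $(0,T)$ and zero elsewhere. There is a Lagrangian solution on $\R$ with $\|Du\|_\infty\le L$ such that
\[
\frac12\int_{\T^n}|v(t,y)|^2dy=E(t)\ \text{ for all }t,\qquad u(t,\cdot)=\id\ \text{ for }t\notin(0,T).
\]
\end{theoremint}

\begin{theoremint}\label{thm:wild}
Let $\bar v$ be a smooth solution of \eqref{euler} on $[0,T]\times\T^n$. Let $\delta>0$, and let $d$ be a constant with $0\le dT<\delta^2/4$. There is $v_0\in L^\infty(\T^n)$ with $\|v_0-\bar v(0)\|_{L^2}\le\delta$ which admits infinitely many Lagrangian solutions on $[0,T]$ with $u(0,\cdot)=\id$, $v(0)=v_0$ and dissipation $d$.
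\end{theoremint}

Every smooth divergence free field generates a smooth solution on some time interval \cite{EM}, so these initial velocities are dense among divergence free fields in $L^2$.

Weak solutions of the Eulerian system \eqref{euler} with compact support in time go back to Scheffer \cite{SCH} and Shnirelman \cite{SHN}. De Lellis and Sz\'ekelyhidi obtained bounded ones by convex integration \cite{DS1}, and showed that the local energy inequality does not restore uniqueness \cite{DS2}. Density of wild data is due to Sz\'ekelyhidi and Wiedemann \cite{SW}. For continuous and H\"older continuous solutions see \cite{DS3,ISE1}, and for the local energy inequality see \cite{ISE2,DK,GK}. These constructions give no Lipschitz bound on a flow map. Indeed, a shear of frequency $\lambda$ which moves with the fluid deforms it at a rate proportional to $\lambda$. The closest result we know is due to Enciso, Pe\~nafiel-Tomico and Peralta-Salas \cite{EPP}. They construct steady H\"older continuous solutions on $\T^3$ whose flow is conjugate to a given smooth flow by a H\"older homeomorphism. To our knowledge, it was not known whether a solution with a bi-Lipschitz flow can fail to be unique or to conserve energy.

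Our velocities are bounded, and we do not claim that they are continuous. As transport fields, however, they behave like Lipschitz fields. By the change of variables above, every bounded weak solution of $\partial_t\theta+\dv(\theta v)=0$ satisfies $\partial_t(\theta(t,u))=0$. Passive scalars are therefore unique and renormalized, and Lipschitz ones remain Lipschitz. With $d>0$, Theorem \ref{thm:wild} shows that anomalous dissipation of energy can occur without any mixing.

As in \cite{TIO}, one may also ask for criticality with respect to inner variations. Replacing $u(t,\cdot)$ by its composition with the time-$\eps$ map of a divergence free field $\zeta(t,\cdot)$, and differentiating \eqref{action} at $\eps=0$, we obtain
\begin{equation}\label{inner}
\iint Du^T\partial_tu\cdot\partial_t\zeta\,dx\,dt=0\qquad\text{for all }\zeta\in C_c^\infty((0,T)\times\T^n;\R^n)\text{ with }\dv\zeta=0.
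\end{equation}
This is a weak form of \eqref{weber}. We call a Lagrangian solution \emph{stationary} if it satisfies \eqref{inner}. The word has its variational meaning here, and does not mean time independent. The classical arguments of Cauchy and Yudovich \cite{YUD} apply to these solutions.

\begin{theoremint}\label{thm:stat}
Let $v_0\in L^\infty(\T^n)$ have bounded vorticity. There is at most one stationary Lagrangian solution on $[0,T]$ with $u(0,\cdot)=\id$ and $v(0)=v_0$.
\end{theoremint}

In particular, the critical points of Theorem \ref{thm:rest} are not stationary.

To prove Theorems \ref{thm:h}--\ref{thm:wild} we write the problem as a differential inclusion whose unknowns include $Du$. We follow the general scheme of M\"uller and \v Sver\'ak \cite{MS} and of \cite{DS1,DS2}, and we carry an energy current along as in \cite{ISE2,DK,GK}. The obstacle is that vortex sheets, on which \cite{DS1} is based, are incompatible with a Lipschitz flow. In fact no plane wave joining two exact states changes the velocity, see Remark \ref{rem:rigid}. The new ingredient is a cycle made of two operations.
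\begin{itemize}
\item A shear wave which travels through the fluid with strain $\Gamma$ turns Reynolds stress into kinetic energy, up to a relative error of order $1/\Gamma$. Repeating only this step would make $Du$ unbounded.
\item A wave at rest in the fluid, whose normal is an eigenvector of the stress, moves the stress out of part of the fluid and shears the remainder. Every eigenvector may be used, because the pressure absorbs the normal stress. These shears generate $\SL(n)$, so we can undo the strain on the part which still carries stress.
\end{itemize}
Each cycle halves the stress and returns to the initial deformation. Like the staircase laminates of \cite{FAR}, the resulting laminate has infinite order, but its support is bounded. We build it in Section \ref{s:lam}. Section \ref{s:approx} realizes it by smooth flows, and Section \ref{s:exact} contains the proofs of the theorems. The cycle needs strains of a definite size, which leaves the following problem.

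\begin{OQ}
Does Theorem \ref{thm:rest} hold with a continuous velocity, or with $\|Du-\id\|_\infty$ arbitrarily small?
\end{OQ}

\subsection{Notation}
We write $(a\otimes k)x=(k\cdot x)a$ and $\cof X=(\det X)X^{-T}$. The divergence of a matrix field is taken row by row. For a matrix, $|X|$ is the operator norm. The set of symmetric matrices is $\Sym(n)$, and
\[
\cone\doteq\{R\in\Sym(n):0<\lambda_{\max}(R)<2\lambda_{\min}(R)\}.
\]
In Section \ref{s:lam}, $C$ denotes constants depending only on $n$. For $f:\T^n\to\R^n$ with zero mean we use the standard symmetric antidivergence, compare \cite{DS3}:
\[
\mathcal Rf\doteq D\psi+D\psi^T-(\dv\psi)\id,\qquad\Delta\psi=f.
\]
It satisfies $\dv\mathcal Rf=f$. It maps $L^r$ to $W^{1,r}$ for $1<r<\infty$, and so it is compact from $L^r$ to $C^0$ for $n<r<\infty$.

\section{Laminates with bounded deformation}\label{s:lam}

\subsection{States and waves}
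A \emph{state} is a point
\[
z=(v,F,p,R,q)\in\R^n\times\SL(n)\times\R\times\Sym(n)\times\R^n.
\]
Its entries represent velocity, deformation gradient, pressure, Reynolds stress and energy current. Exact solutions take values in $K\doteq\{R=0,\ q=0\}$. The momentum flux, energy and energy flux of $z$ are
\begin{equation}\label{cons}
S\doteq v\otimes v+p\id+R,\qquad e\doteq\tfrac12(|v|^2+\tr R),\qquad Q\doteq(e+p)v+Rv+q.
\end{equation}
Since $p=(\tr S-2e)/n$, the quantities $(v,F,S,e,Q)$ are also global smooth coordinates on the set of states.

\begin{definition}\label{def:wave}
Let $z$ be a state, $k$ a unit vector, $a\perp k$ and $c\in\R$. Set $j\doteq v\cdot k-c$ and $w\doteq ja$. Suppose that $\dot S\in\Sym(n)$, $\dot e\in\R$ and $\dot Q\in\R^n$ satisfy
\begin{equation}\label{RH}
\dot Sk=cw,\qquad\dot Q\cdot k=c\dot e.
\end{equation}
The \emph{wave} through $z$ with these data is the curve $s\mapsto z(s)$ whose coordinates $(v,F,S,e,Q)$ are
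\[
\big(v+sw,\ (\id+s\,a\otimes k)F,\ S+s\dot S,\ e+s\dot e,\ Q+s\dot Q\big).
\]
\end{definition}

Along a wave, $p$ is affine and $R=S-p\id-v\otimes v$ is concave. For each $s_0$, the curve $s\mapsto z(s_0+s)$ is again a wave. If $z'$ is another state, we obtain a wave through $z'$ by keeping $k,a,c,\dot e,\dot Q$ and replacing $\dot S$ with
\begin{equation}\label{transfer}
\dot S+c\,\big((v'-v)\cdot k\big)(a\otimes k+k\otimes a).
\end{equation}
We call it the \emph{transfer} of the wave to $z'$. It depends smoothly on $z'$.

For a set $A$ of states let $A^{(0)}\doteq A$. Let $A^{(i+1)}$ be the set of states $z$ admitting a wave with $z(s_1),z(s_2)\in A^{(i)}$ for some $s_1<0<s_2$. Constant waves show that $A^{(i)}\subset A^{(i+1)}$. We put $A^{\lc}\doteq\bigcup_iA^{(i)}$, and we say that $z$ \emph{splits into} $A$ if $z\in A^{\lc}$. Splittings can be composed: $A\subset B^{\lc}$ implies $A^{\lc}\subset B^{\lc}$. By \eqref{transfer}, if $A$ is open, then so are all $A^{(i)}$ and $A^{\lc}$.

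\begin{lemma}\label{lem:waves}
Let $z$ be a state and $k$ a unit vector.
\begin{enumerate}
\item[(a)] If $q=0$, $Rk=\lambda k$ and $a\perp k$, then the following curve is a wave:
\[
s\mapsto\big(v,\ (\id+s\,a\otimes k)F,\ p-s\lambda,\ (1+s)R,\ 0\big).
\]
\item[(b)] Let $\tau\perp k$ be a unit vector, $\gamma>0$, $j\in\R$ and $\kappa\doteq\gamma\,\tau\cdot Rk$. Then $z$ splits into the two states
\begin{gather*}
v_\pm=v\pm j\gamma\tau,\qquad F_\pm=(\id\pm\gamma\,\tau\otimes k)F,\qquad p_\pm=p\pm\tfrac3n\kappa,\qquad q_\pm=q+j^3\gamma^2k,\\
R_\pm=R-j^2\gamma^2\tau\otimes\tau\mp j^2\gamma(\tau\otimes k+k\otimes\tau)\pm\kappa\big(\tau\otimes\tau-\tfrac3n\id\big).
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
Adding a vector $b$ to $v$, with $F,p,R,q$ fixed, changes $S,e,Q$ into
\[
S+b\otimes v+v\otimes b+b\otimes b,\qquad e+b\cdot v+\tfrac12|b|^2,\qquad Q+Sb+eb+(b\cdot v)b+\tfrac12|b|^2(v+b).
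\]
This change is affine in $(v,S,e,Q)$. Since $w\cdot k=0$, it preserves \eqref{RH} once $c$ is replaced by $c+b\cdot k$. It therefore maps waves to waves, and we may assume $v=0$. Then $c=-j$. With $\dot p\doteq(\tr\dot S-2\dot e)/n$, formulas \eqref{cons} give $p(s)=p+s\dot p$ and
\begin{align}
R(s)&=R+s(\dot S-\dot p\id)-s^2w\otimes w,\label{Rs}\\
q(s)&=q+s\big(\dot Q-(e+p)w-Rw\big)-s^2(\dot ew+\dot Sw)+s^3|w|^2w.\label{qs}
\end{align}
For (a), take $j=0$, $\dot S=R-\lambda\id$, $\dot e=\frac12\tr R$ and $\dot Q=0$. Then \eqref{RH} holds and $\dot p=-\lambda$.

For (b), take $a=\gamma\tau$ and
\[
\dot S=-j^2\gamma(\tau\otimes k+k\otimes\tau)+\kappa\,\tau\otimes\tau,\qquad\dot e=-\kappa,\qquad\dot Q=(e+p)w+Rw-|w|^2w.
\]
Then $\dot Sk=-jw$ and $\dot Q\cdot k=j\kappa$, which is \eqref{RH}. Moreover $\dot p=3\kappa/n$ and $\dot ew+\dot Sw=-j^3\gamma^2k$. Now evaluate \eqref{Rs} and \eqref{qs} at $s=\pm1$.
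\end{proof}

\begin{remark}\label{rem:rigid}
Suppose $R(0)=R(s)=0$ for some $s\neq0$, and normalize $v=0$. Applying \eqref{Rs} to $k$ gives $\dot p\,k=-j^2a$. Since $a\perp k$, we get $\dot p=0$ and $w=0$. So a wave joining two points of $K$ changes neither the pressure nor the velocity.
\end{remark}

\subsection{Removing the stress}
A small energy current can be removed at small cost.

\begin{lemma}\label{lem:current}
Let $0<\alpha\le1$, and let $z$ satisfy $|q|\le\alpha|R|^{3/2}$. Then $z$ splits into states $z'$ with $q'=0$ and
\[
|F'F^{-1}-\id|\le C\alpha,\qquad|v'-v|\le C\alpha^{1/3}|R|^{1/2},\qquad|p'-p|+|R'-R|\le C\alpha^{1/3}|R|.
\]
\end{lemma}

\begin{proof}
For $i=1,\dots,n$ in turn, apply Lemma \ref{lem:waves}(b) to every state obtained so far. Take for $k$ the $i$-th coordinate vector and for $\tau$ another one, and set $\gamma=\alpha$ and $j^3\alpha^2=-q_i$. This cancels the $i$-th component of the current and does not change the others. We have $|j|\le\alpha^{-1/3}|R|^{1/2}$, so $|j|\gamma\le\alpha^{2/3}|R|^{1/2}$ and $j^2\gamma\le\alpha^{1/3}|R|$. By induction the stresses stay bounded by $C|R|$, so $|\kappa|\le C\alpha|R|$ at each step. The estimates follow.
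\end{proof}

Given an orthonormal basis, a \emph{chain} of length $N$ from $G\in\SL(n)$ is a sequence $G=G_0,G_1,\dots,G_N=\id$ with
\[
G_{i+1}=(\id+b_i\otimes k_i)G_i,\qquad k_i\text{ a vector of the basis},\qquad b_i\perp k_i.
\]

\begin{lemma}\label{lem:chain}
For $\ell\ge1$ and $\delta>0$ there is $N=N(n,\ell,\delta)\ge1$ with the following property. For every orthonormal basis and every $G\in\SL(n)$ with $|G|\le\ell$, there is a chain of length $N$ from $G$ with $|b_i|\le\delta$ and $|G_i|\le\ell+\delta$.
\end{lemma}

\begin{proof}
After conjugating by an orthogonal matrix, we may assume that the basis is the standard one. Let $H\in\SL(n)$ with $|H-\id|=\sigma$ small. Gaussian elimination writes $H$ as a product of a bounded number of elementary matrices and a diagonal matrix, all within $C\sigma$ of $\id$. The diagonal factor is a product of $n-1$ blocks $\operatorname{diag}(r,1/r)$ with $|r-1|\le C\sigma$. If $xy=r-1$ and $|x|=|y|$, then
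\[
\begin{pmatrix}r&0\\0&1/r\end{pmatrix}=\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}1&0\\y&1\end{pmatrix}\begin{pmatrix}1&-x/r\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-yr&1\end{pmatrix}.
\]
So $H$ is a product of at most $C$ elementary matrices, each within $C\sqrt\sigma$ of $\id$.

Write $G=OP$ in polar form. Join $G$ to $O$ by $s\mapsto OP^{1-s}$, and $O$ to $\id$ by a shortest path in $\mathrm{SO}(n)$. This path stays in $\{X\in\SL(n):|X|\le\ell\}$, and its length is bounded in terms of $n$ and $\ell$. Divide it into $m$ pieces of equal length, and apply the first paragraph to the quotients of consecutive points. For $m$ large, depending only on $n,\ell,\delta$, this gives the required chain. Steps with $b_i=0$ make the length independent of $G$.
\end{proof}

The next lemma restores the deformation while moving almost all of the stress into a single state.

\begin{lemma}\label{lem:steer}
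Let $z=(v,GF_*,p,R,0)$, and let $(G_i)$ be a chain of length $N$ from $G$ for an orthonormal eigenbasis of $R$. Let $\eta\in(0,1]$ and $\theta\in(0,1)$. Then $z$ splits into the state
\begin{equation}\label{kept}
\big(v,\ F_*,\ p_N,\ (1+\eta)^NR,\ 0\big)
\end{equation}
and the states
\begin{equation}\label{shed}
\Big(v,\ \big(\id-\tfrac{1-\theta}{\eta}\,b_i\otimes k_i\big)G_iF_*,\ p_i,\ \theta(1+\eta)^iR,\ 0\Big),\qquad0\le i<N,
\end{equation}
where $|p_i-p|\le N(1+\eta)^N|R|$ for $0\le i\le N$.
\end{lemma}

\begin{proof}
Suppose we have reached a state with deformation $G_iF_*$ and stress $(1+\eta)^iR$. The vector $k_i$ is an eigenvector of this stress. Use Lemma \ref{lem:waves}(a) with $k=k_i$ and $a=b_i/\eta$. At $s=\theta-1$ we find the state \eqref{shed}. At $s=\eta$ we find deformation $G_{i+1}F_*$ and stress $(1+\eta)^{i+1}R$. In both cases the pressure changes by at most $(1+\eta)^i|R|$.
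\end{proof}

We can now construct the laminate described in the introduction.

\begin{prop}\label{prop:core}
There is $L_0=L_0(n)\ge1$ with the following property. Let $z$ be a state with $R\in\cone$ and $q=0$. For every $\eps>0$, $z$ splits into states $z'$ with $R'\in\cone$, $|R'|<\eps$, $q'=0$ and
\[
|F'|\le L_0|F|,\qquad|v'-v|\le L_0|R|^{1/2},\qquad|p'-p|\le L_0|R|.
\]
\end{prop}

\begin{proof}
Put $\mu\doteq\lambda_{\min}(R)/8$, so that $|R|/16<\mu\le|R|/8$. Let $\Gamma$ be a large number, to be fixed in Step 2. Until then, constants do not depend on $\Gamma$.

\emph{Step 1: reducing the stress.} We apply Lemma \ref{lem:waves}(b) $n$ times, each time to every state obtained so far. If such a state has stress $\tilde R$, we take orthonormal eigenvectors $\tau,k$ of $\tilde R$, with $\tau$ belonging to the largest eigenvalue, and we set
\[
\gamma=\Gamma,\qquad j^2\Gamma^2=\lambda_{\max}(\tilde R)-\mu.
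\]
Then $\kappa=0$. The new stresses are $\tilde R-(\lambda_{\max}(\tilde R)-\mu)\tau\otimes\tau$, up to an error of norm $j^2\Gamma\le|\tilde R|/\Gamma$. By Weyl's inequality and induction, after $i$ steps the ordered eigenvalues are within $C|R|/\Gamma$ of those obtained from the eigenvalues of $R$ by replacing the $i$ largest with $\mu$. In particular $j$ is real at each step if $\Gamma$ is large. At each step the velocity changes by $|j|\Gamma\le C|R|^{1/2}$, and the current changes by $|j|^3\Gamma^2\le C|R|^{3/2}/\Gamma$. After $n$ steps we have states with pressure $p$, stress within $C|R|/\Gamma$ of $\mu\id$, and current at most $C|R|^{3/2}/\Gamma$.

\emph{Step 2: removing the current.} For $\Gamma$ large, Lemma \ref{lem:current} applies to these states with $\alpha=C/\Gamma$. We obtain states $z'$ with $q'=0$ and
\[
|R'-\mu\id|\le C\Gamma^{-1/3}|R|.
\]
Fix $\Gamma=\Gamma(n)$ so that the right-hand side is at most $\mu/4$. Then $R'\in\cone$ and $|R'|\le\frac5{32}|R|$. Moreover $|v'-v|\le C|R|^{1/2}$, $|p'-p|\le C|R|$, and $F'=GF$ with $|G|\le\ell$ for some $\ell=\ell(n)$.

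\emph{Step 3: restoring the deformation.} Let $N=N(n,\ell,1)$ be given by Lemma \ref{lem:chain}. Apply Lemma \ref{lem:steer} to each $z'$, with $F_*=F$ and $\eta=1/N$. Since $(1+\eta)^N\le3$, the state \eqref{kept} has deformation exactly $F$, and its stress lies in $\cone$ and has norm at most $|R|/2$. The states \eqref{shed} have deformation of norm at most $(1+N)(\ell+1)|F|$. Their stresses lie in $\cone$, and have norm less than $\eps$ if $\theta$ is small. In all these states the current vanishes, the velocity is within $C|R|^{1/2}$ of $v$, and the pressure is within $C|R|$ of $p$.

\emph{Step 4: iteration.} We leave the states \eqref{shed} as they are, and repeat Steps 1--3 on the states \eqref{kept}. After finitely many cycles their stress is also smaller than $\eps$. Every cycle starts from the same deformation $F$, so the bound on the deformation does not deteriorate. The changes of velocity and pressure are bounded by $C\sum_i2^{-i/2}|R|^{1/2}$ and $C\sum_i2^{-i}|R|$.
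\end{proof}

\subsection{An open set of states}
Localizing a wave creates errors, so we need an open set of states in which all splittings take place. Fix $\Lambda>L_0$ and $M>0$. For $r,\eps>0$ let
\[
P(r,\eps)\doteq\{z:\ |F|\le\Lambda-r,\ \ |v|\le M-r,\ \ |p|\le M-r,\ \ R\in\cone,\ \ |R|<\eps,\ \ q=0\},
\]
and define
\[
U\doteq\bigcup_{r>0}\ \bigcap_{\eps>0}P(r,\eps)^{\lc}.
\]

\begin{prop}\label{prop:U}
The set $U$ has the following properties.
\begin{enumerate}
\item[(i)] It is open and bounded, and $U^{\lc}=U$. On $U$ we have $|F|<\Lambda$, $|v|<M$ and $R>0$.
\item[(ii)] For every $\eps>0$, $U=\{z\in U:|R|+|q|<\eps\}^{\lc}$.
\item[(iii)] It contains every state with $R\in\cone$, $q=0$, $L_0|F|<\Lambda$, $|v|+L_0|R|^{1/2}<M$ and $|p|+L_0|R|<M$.
\end{enumerate}
\end{prop}

\begin{proof}
Property (iii) is Proposition \ref{prop:core}. The sets $P(r,\eps)$ increase as $r$ decreases, so $U^{\lc}=U$. Along waves, $v,F,S,e,Q$ are affine and $R$ is concave. This gives boundedness and the inequalities in (i). We claim that
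\begin{equation}\label{claim}
\text{for every $r>0$ there is $\eps(r)>0$ such that }P(r,\eps(r))\subset U.
\end{equation}
We may assume $\Lambda-r\ge1$, as otherwise $P(r,\eps)$ is empty. Choose $\delta>0$ with $(1+\delta)(\Lambda-r+\delta)<\Lambda$, and let $N=N(n,\Lambda-r,\delta)$. Given $z\in P(r,\eps)$, apply Lemma \ref{lem:steer} with $G=F$, $F_*=\id$ and $\eta=1$. The states \eqref{shed} have deformation of norm at most $(1+\delta)(\Lambda-r+\delta)$, and arbitrarily small stress. The state \eqref{kept} has deformation $\id$ and stress $2^NR$. By Proposition \ref{prop:core}, it splits into states with arbitrarily small stress and deformation of norm at most $L_0<\Lambda$. In total, the velocity changes by at most $L_0(2^N\eps)^{1/2}$ and the pressure by at most $(N+L_0)2^N\eps$. If $\eps=\eps(r)$ makes both numbers smaller than $r/2$, then $z\in U$. This proves \eqref{claim}, and (ii) follows from it.

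Next let $z\in P(2r,\eps(r))$. The set $P(r,\eps(r))$ is a neighborhood of $z$ within $\{q=0\}$. Fix $\alpha>0$ small. Since $R\ne0$, all states sufficiently close to $z$ satisfy the hypothesis of Lemma \ref{lem:current}, and that lemma splits them into $P(r,\eps(r))\subset U$. Hence $P(2r,\eps(r))$ lies in the interior $U^\circ$ of $U$. Every point of $U$ splits into $P(2r,\eps(r))$ for some $r$. Thus $U\subset(U^\circ)^{\lc}\subset U$, and $(U^\circ)^{\lc}$ is open.
\end{proof}

\section{Approximate solutions}\label{s:approx}

Fix a bounded open interval $I$ and a smooth function $d$ on $I\times\T^n$. A \emph{subsolution} on $I$ is a pair $(u,z)$, where $u$ is a smooth flow and $z=z(t,y)$ is a smooth field of states, such that
\begin{equation}\label{sub}
\partial_tu=v(t,u),\qquad Du=F(t,u),\qquad\partial_tv+\dv S=0,\qquad\partial_te+\dv Q=-d.
\end{equation}
No regularity is required at the endpoints of $I$. The \emph{total energy} of a subsolution is $E(t)\doteq\int_{\T^n}e(t,y)\,dy$. By a \emph{ball} we mean a space-time ball of radius less than $1/2$ with closure in $I\times\T^n$. We identify it with a Euclidean ball.

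\subsection{Localized waves}
As in \cite{MS}, we preserve the volume constraint by using the flow of a divergence free field.

\begin{lemma}\label{lem:plane}
Let $(u,z)$ be a subsolution, $B$ a ball and $\chi\in C_c^\infty(B)$. Let $h$ be a smooth $1$-periodic function with zero mean. Fix a wave with data as in Definition \ref{def:wave}, and let $s\mapsto z(t,y;s)$ be its transfer to $z(t,y)$. Put $\varphi_\eps\doteq(k\cdot y-ct)/\eps$. Then there are subsolutions $(u_\eps,z_\eps)$ with the same total energy as $(u,z)$, equal to $(u,z)$ outside the time projection of $B$, such that as $\eps\to0$
\[
\|u_\eps-u\|_\infty\to0,\qquad\big\|z_\eps-z(\cdot\,;\chi h(\varphi_\eps))\big\|_\infty\to0,\qquad\sup_t\|v_\eps(t)-v(t)\|_{H^{-1}}\to0.
\]
Finitely many waves whose cut-off functions have disjoint supports can be inserted simultaneously.
\end{lemma}

\begin{proof}
Write $j=v(t,y)\cdot k-c$, and let $\dot S=\dot S(t,y)$ be given by \eqref{transfer}, so that $\dot Sk=cja$. Let $H$ be periodic with $H''=h$.

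\emph{Step 1: the flow.} Set $g\doteq\chi H(\varphi_\eps)$ and $W\doteq\eps^2\big((a\cdot\nabla g)k-(k\cdot\nabla g)a\big)$. For each $t$, the field $W(t,\cdot)$ is divergence free and vanishes outside $\spt\chi$. Let $\Psi(t,\cdot)$ be its time-one map, extended periodically. Writing the trajectory from $y$ as $y+\eps\xi(s)$, we find $\xi(0)=0$ and
\[
\frac{d\xi}{ds}=-\chi H'(\varphi+k\cdot\xi)\,a+\eps H(\varphi+k\cdot\xi)\big((a\cdot\nabla\chi)k-(k\cdot\nabla\chi)a\big).
\]
Here $\chi$ and $\nabla\chi$ are evaluated at $(t,y+\eps\xi)$, and $\varphi=\varphi_\eps(t,y)$. Regard $\varphi$ as an independent parameter. Then $\Xi\doteq\xi(1)$ is a smooth function of $(\eps,t,y,\varphi)$, including at $\eps=0$. It is periodic in $\varphi$ and vanishes for $(t,y)\notin\spt\chi$. Since $a\perp k$, at $\eps=0$ we have $\Xi=-\chi H'(\varphi)a$. With $\varphi=\varphi_\eps$,
\begin{equation}\label{Psi}
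\Psi=y+\eps\Xi,\qquad D\Psi=\id+\partial_\varphi\Xi\otimes k+\eps D_y\Xi,\qquad\partial_t\Psi=-c\,\partial_\varphi\Xi+\eps\,\partial_t\Xi.
\end{equation}
Define the smooth flow $u_\eps$ by $\Psi(t,u_\eps)=u$. Then $\|u_\eps-u\|_\infty=O(\eps)$. Its velocity and deformation, as functions of $(t,y)$, are
\[
v_\eps=(D\Psi)^{-1}\big(v(t,\Psi)-\partial_t\Psi\big),\qquad F_\eps=(D\Psi)^{-1}F(t,\Psi).
\]
Since $\det D\Psi=1$, the inverse of $D\Psi$ is a polynomial in its entries. By \eqref{Psi},
\begin{equation}\label{vF}
F_\eps=(\id+\chi h(\varphi_\eps)\,a\otimes k)F+O(\eps),\qquad v_\eps-v=\omega(\eps,t,y,\varphi_\eps),
\end{equation}
where $\omega$ is smooth, periodic in $\varphi$, zero for $(t,y)\notin\spt\chi$, and $\omega(0,t,y,\varphi)=\chi h(\varphi)ja$.

A smooth function of $(t,y,\varphi)$ which is supported in $B$ and periodic with zero mean in $\varphi$, when evaluated at $\varphi=\varphi_\eps$, tends weakly to zero in $y$, uniformly in $t$. This follows by integrating by parts in the direction $k$. In particular $\sup_t\|v_\eps-v\|_{H^{-1}}\to0$.

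\emph{Step 2: the momentum equation.} Let
\[
f_\eps\doteq\partial_t(v_\eps-v)+\dv\big(\chi h(\varphi_\eps)\dot S\big).
\]
The field $v_\eps-v$ is divergence free and, at each time, compactly supported in a Euclidean ball. So it has zero mean, and the same is true of $f_\eps$. The terms of order $1/\eps$ in $f_\eps$ are $\eps^{-1}\chi h'(-cja+\dot Sk)=0$. Expanding $\omega$ in $\eps$, we obtain $f_\eps=f_0(t,y,\varphi_\eps)+O(\eps)$, where
\[
f_0=-c\,\partial_\varphi\partial_\eps\omega\big|_{\eps=0}+h(\varphi)\big(\partial_t(\chi j)\,a+\dv(\chi\dot S)\big).
\]
This function has zero mean in $\varphi$. Thus $f_\eps(t,\cdot)$ is bounded and tends weakly to zero, uniformly in $t$. By compactness of $\mathcal R$ we get $\|\mathcal Rf_\eps\|_\infty\to0$. Set
\[
S_\eps\doteq S+\chi h(\varphi_\eps)\dot S-\mathcal Rf_\eps.
\]
This field is symmetric, and $\partial_tv_\eps+\dv S_\eps=0$.

\emph{Step 3: the energy equation.} By \eqref{RH}, $\dot Q=c\dot e\,k+b$ with $b\perp k$. Let $\zeta\doteq\eps\chi H'(\varphi_\eps)$ and
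\[
e_\eps\doteq e+\dot e\,k\cdot\nabla\zeta,\qquad Q_\eps\doteq Q-\dot e\,\partial_t\zeta\,k+(k\cdot\nabla\zeta)b-(b\cdot\nabla\zeta)k.
\]
Then $\partial_te_\eps+\dv Q_\eps=-d$, and $\int e_\eps\,dy=\int e\,dy$. Moreover
\[
e_\eps=e+\chi h(\varphi_\eps)\dot e+O(\eps),\qquad Q_\eps=Q+\chi h(\varphi_\eps)\dot Q+O(\eps).
\]

The state $z_\eps$ with coordinates $(v_\eps,F_\eps,S_\eps,e_\eps,Q_\eps)$ has the required properties. All changes are confined to $\spt\chi$, except for $\mathcal Rf_\eps$, which is linear in $f_\eps$. This proves the last assertion as well.
\end{proof}

\subsection{Reducing the error}
The next estimate holds on every time slice, which will make our velocities continuous in time with values in $L^2$.

\begin{prop}\label{prop:step}
Let $(u,z)$ be a subsolution on $I$ with values in $U$. Let $J\subset J'\Subset I$, with $J$ compact and $J'$ an open interval, and let $\delta>0$. There is a subsolution $(\tilde u,\tilde z)$ with values in $U$ and the same total energy, equal to $(u,z)$ for $t\notin J'$, such that
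\begin{gather}
\|\tilde u-u\|_\infty+\sup_{t\in I}\|\tilde v(t)-v(t)\|_{H^{-1}}\le\delta,\label{close}\\
\sup_{t\in J}\int_{\T^n}|\tilde R|+|\tilde q|\,dy\le\delta.\label{small}
\end{gather}
\end{prop}

\begin{proof}
Let $A\doteq\{z\in U:|R|+|q|<\delta/2\}$. By Proposition \ref{prop:U}, the open sets $A^{(i)}$ increase to $U$. So the compact set $z(J\times\T^n)$ lies in some $A^{(i_0)}$. For $\sigma>0$, say that a subsolution with values in $U$ has property $(i,\sigma)$ if
\[
|\{y\in\T^n:z(t,y)\in A^{(i)}\}|\ge1-\sigma\qquad\text{for all }t\in J.
\]
We show that, for $i\ge1$, property $(i,\sigma)$ can be turned into $(i-1,4\sigma)$ by a perturbation which is supported in $J'$, preserves the total energy, and is arbitrarily small in the sense of \eqref{close}. This suffices. Indeed, $(u,z)$ has property $(i_0,\sigma)$ for every $\sigma$. After $i_0$ steps, the left-hand side of \eqref{small} is at most $\delta/2+4^{i_0}\sigma\sup_U(|R|+|q|)$.

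Assume property $(i,\sigma)$. The set $\{(t,y)\in J'\times\T^n:z(t,y)\in A^{(i)}\}$ is open. Since $J$ is compact, this set contains a compact set $Y$ whose slices have measure at least $1-2\sigma$ for all $t\in J$. At each point of $Y$ choose a wave through $z$ with $z(s_1),z(s_2)\in A^{(i-1)}$, where $s_1<0<s_2$. On the closure of a small ball around this point, contained in $J'\times\T^n$, the transfers of the wave still satisfy $z(t,y;s_1),z(t,y;s_2)\in A^{(i-1)}$. Since $U^{\lc}=U$, we also have $z(t,y;s)\in U$ there for $s\in[s_1,s_2]$.

Cover $Y$ by finitely many such balls $B_1,\dots,B_m$. Put $O_l\doteq B_l\setminus\bigcup_{l'<l}\overline{B_{l'}}$ and $\Sigma\doteq\bigcup_l\partial B_l$. The set $\Sigma$ is compact and each of its time slices is a null set. By compactness, it has an open neighborhood $\Sigma'$ all of whose slices have measure at most $\sigma$. Choose $\chi_l\in C_c^\infty(O_l;[0,1])$ equal to $1$ on $O_l\setminus\Sigma'$. Let $s_1,s_2$ be the parameters belonging to $B_l$. Choose a smooth $1$-periodic function $h_l$ with zero mean and values in $[s_1,s_2]$, which equals $s_1$ or $s_2$ except on a set of measure at most $\sigma/(2m)$ in each period. For $\eps\le1$, the points of a slice of $B_l$ at which $h_l(\varphi_\eps)\notin\{s_1,s_2\}$ form a set of measure at most $\sigma/m$.

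Insert these $m$ waves by Lemma \ref{lem:plane}. On $\overline{J'}\times\T^n$, the new field of states is uniformly close to a field which takes values in a compact subset of $U$ independent of $\eps$. At points where $\chi_l=1$ and $h_l(\varphi_\eps)\in\{s_1,s_2\}$, the latter field takes values in a fixed compact subset of $A^{(i-1)}$. For $t\in J$, these points fill a set of measure at least $1-2\sigma-\sigma-\sigma$. So for small $\eps$ the new subsolution takes values in $U$ and has property $(i-1,4\sigma)$.
\end{proof}

\section{Exact solutions}\label{s:exact}

Theorems \ref{thm:h}--\ref{thm:wild} all follow from the next statement.

\begin{prop}\label{prop:exact}
Let $(\bar u,\bar z)$ be a subsolution on $I$ with values in $U$ and total energy $E$. For every $\delta>0$ there is a Lagrangian solution $u$ on $I$ with dissipation $d$ such that
\[
\|Du\|_\infty\le\Lambda,\qquad\frac12\int_{\T^n}|v(t,y)|^2dy=E(t)\quad\text{for all }t\in I.
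\]
Moreover, $\|u(t)-\bar u(t)\|_\infty+\|v(t)-\bar v(t)\|_{H^{-1}}$ is at most $\delta$ on $I$, and it tends to zero at the endpoints of $I$.
\end{prop}

\begin{proof}
Let $J_1\subset J_2\subset\cdots$ be compact intervals whose interiors exhaust $I$. Start from $(u_0,z_0)=(\bar u,\bar z)$. By Proposition \ref{prop:step} we construct subsolutions $(u_m,z_m)$ with values in $U$ and total energy $E$, each differing from the previous one only on a compact time interval, such that
\begin{gather}
\|u_m-u_{m-1}\|_\infty+\sup_{t\in I}\|v_m-v_{m-1}\|_{H^{-1}}\le2^{-m}\delta,\qquad\sup_{t\in J_m}\int|R_m|+|q_m|\,dy\le2^{-m},\label{it1}\\
\sup_{t\in I}\Big|\int(v_m-v_{m-1})\cdot v_l\,dy\Big|\le2^{-m}\quad\text{for all }l<m.\label{it2}
\end{gather}
Condition \eqref{it2} can be met by taking the perturbation small in $H^{-1}$, because the finitely many fields $v_l$ are bounded in $H^1$ on compact time intervals.

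We have $\|v_m(t)\|_{L^2}^2=2E(t)-\int\tr R_m\,dy$ and $R_m>0$. Hence, for $m>l\ge1$ and $t\in J_l$,
\begin{equation}\label{cauchy}
\|v_m-v_l\|_{L^2}^2=\|v_m\|_{L^2}^2-\|v_l\|_{L^2}^2-2\int(v_m-v_l)\cdot v_l\,dy\le(n+2)2^{-l}.
\end{equation}
So $v_m\to v$ in $L^2$, locally uniformly in $t$. In particular $v\in C(I;L^2)$ and $\frac12\|v(t)\|_{L^2}^2=E(t)$. The states $z_m$ are uniformly bounded, and $R_m,q_m\to0$ in $L^1$. Along a subsequence, $p_m$ converges weakly-$*$ in $L^\infty$ to some $p$. By \eqref{cons}, the last two equations in \eqref{sub} pass to the limit and give \eqref{euler} and \eqref{LE}.

The flows $u_m$ converge uniformly to a map $u$. They satisfy $|\partial_tu_m|\le M$, $|Du_m|\le\Lambda$ and $|(Du_m)^{-1}|\le\Lambda^{n-1}$. By weak continuity of the determinant, $u$ is a bi-Lipschitz flow. The maps $u_m(t,\cdot)$ and $u(t,\cdot)$ preserve measure. Approximating $v(t)$ in $L^2$ by continuous fields, we deduce that $v_m(t,u_m)\to v(t,u)$ in $L^2$ for every $t$. Therefore $\partial_tu=v(t,u)$, and $u$ is a Lagrangian solution. The last assertion follows from \eqref{it1}, since each increment vanishes near the endpoints of $I$.
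\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:h}]
Let $\bar v$ and $\bar F$ be defined by $\partial_t\bar u=\bar v(t,\bar u)$ and $D\bar u=\bar F(t,\bar u)$. Since $\partial_t\bar v$ has zero mean, we may set $\bar S\doteq-\mathcal R(\partial_t\bar v)$ and $\Pi\doteq\bar S-\bar v\otimes\bar v$. Let $\bar e$ solve the linear transport equation
\[
\partial_t\bar e+\bar v\cdot\nabla\bar e=-d-\dv(\Pi\bar v),\qquad\bar e(0,\cdot)=e_0,
\]
where $e_0$ is a constant. Put $\bar p\doteq(\tr\bar S-2\bar e)/n$, $\bar R\doteq\Pi-\bar p\id$ and $\bar q\doteq0$. The quantities \eqref{cons} for this state are $\bar S$, $\bar e$ and $\bar e\bar v+\Pi\bar v$. So $(\bar u,\bar z)$ is a subsolution on $(0,T)$.

Increasing $e_0$ adds a positive multiple of $\id$ to $\bar R$. We fix $e_0$ so large that $\bar R\in\cone$ everywhere. Let $L\doteq2L_0$ and $\Lambda\doteq L\|D\bar u\|_\infty$. For $M$ large, $\bar z$ takes values in $U$ by Proposition \ref{prop:U}(iii). Proposition \ref{prop:exact} concludes the proof.
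\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rest}]
Let $\rho\doteq2E/n$. The flow $\bar u(t,x)=x$ and the state $\bar z=(0,\id,-\rho,\rho\id,0)$ form a subsolution on $(0,T)$ with $d=-E'$ and total energy $E$. It takes values in $U$ if $\Lambda=L$ and $M$ is large. Proposition \ref{prop:exact} gives a solution on $(0,T)$ with $u(t,\cdot)\to\id$ and $\|v(t)\|_{L^2}\to0$ at both endpoints. Extend it by $u(t,\cdot)=\id$ and $p=0$. Since $v\in C(\R;L^2)$, the equations hold across $t=0$ and $t=T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wild}]
By local well-posedness \cite{EM}, $\bar v$ and its pressure $\pi$ extend smoothly to the closure of an open interval $I=(-t_1,T_1)\supset[0,T]$. We take $I$ so small that $\rho(t)\doteq\frac2n(\delta^2/4-dt)$ is positive on it. Let $\bar u$ be the flow of $\bar v$, with $D\bar u=\bar F(t,\bar u)$. Then
\[
\bar z\doteq(\bar v,\ \bar F,\ \pi-\rho,\ \rho\id,\ 0)
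\]
defines a subsolution with dissipation $d$ and total energy $E(t)=\frac12\|\bar v(t)\|_{L^2}^2+\delta^2/4-dt$. It takes values in $U$ for $\Lambda$ and $M$ large.

Following \cite{DS2}, we first remove the stress at time zero only. Run the iteration \eqref{it1}--\eqref{it2} with $J_m=\{0\}$, with a small $\delta'$ in place of $\delta$, and with the $m$-th perturbation supported in $|t|<2^{-m}\min\{t_1,T\}$. The sequence is eventually constant on compact subsets of $(0,T_1)$. So its limit $(u_*,z_*)$ is a subsolution on $(0,T_1)$ with values in $U$ and total energy $E$. The convergence of $u_m$ is uniform on $I$, and that of $v_m$ takes place in $C(I;H^{-1})$. By \eqref{cauchy} at $t=0$, the fields $v_m(0)$ converge in $L^2$ to a bounded field $v_0=v_*(0)$ with $\frac12\|v_0\|_{L^2}^2=E(0)$. For $\delta'$ small,
\[
\|v_0-\bar v(0)\|_{L^2}^2=\frac{\delta^2}2-2\int(v_0-\bar v(0))\cdot\bar v(0)\,dy\le\delta^2.
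\]

Now apply Proposition \ref{prop:exact} to $(u_*,z_*)$ on $(0,T_1)$. As $t\downarrow0$, the resulting solution satisfies $v(t)\to v_0$ in $H^{-1}$ and $\frac12\|v(t)\|_{L^2}^2=E(t)\to\frac12\|v_0\|_{L^2}^2$. Hence $v\in C([0,T];L^2)$ and $v(0)=v_0$. Relabeling the particles by the volume preserving bi-Lipschitz map $u_*(0,\cdot)^{-1}$, we arrange that $u(0,\cdot)=\id$. This does not change $v$ or $p$.

We can make $v(T)$ arbitrarily close to $v_*(T)$ in $H^{-1}$. But $v(T)\neq v_*(T)$, because $R_*>0$ gives $\frac12\|v_*(T)\|_{L^2}^2<E(T)$. So there are infinitely many distinct solutions.
\end{proof}

\subsection{Stationary points}

\begin{proof}[Proof of Theorem \ref{thm:stat}]
Let $u$ be a stationary Lagrangian solution with the given data, and put $V(t)\doteq Du^Tv(t,u)$. The map $t\mapsto v(t,u(t,\cdot))$ is continuous in $L^2$, and $t\mapsto Du(t)$ is weakly-$*$ continuous in $L^\infty$. So $V$ is weakly continuous in $L^2$, and $V(0)=v_0$. By \eqref{inner}, for each $t$ we have $V(t)=v_0+\nabla\phi$ with $\phi\in W^{1,2}(\T^n)$. Let $X\doteq u(t,\cdot)^{-1}$. In terms of differential forms,
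\[
v(t)\cdot dy=\sum_i(v_0^i\circ X)\,dX^i+d(\phi\circ X).
\]
The field $v_0$ is divergence free and has bounded vorticity, so $v_0\in W^{1,2}$. Since $X$ is bi-Lipschitz, we may take the exterior derivative and obtain $d(v(t)\cdot dy)=X^*d(v_0\cdot dx)$. Thus $\curl v$ is bounded on $[0,T]\times\T^n$. The Calder\'on--Zygmund inequality gives $\|Dv(t)\|_{L^r}\le C_1r$ for all $r\ge2$, with $C_1$ independent of $r$ and $t$.

Let $v,v'$ be the velocities of two such solutions. Both belong to $L^\infty_t(W^{1,2}\cap L^\infty)$, which justifies the energy estimate for $w\doteq v-v'$:
\[
\frac d{dt}\|w\|_{L^2}^2\le2\int|Dv||w|^2dy\le C_2\,r\,\|w\|_{L^2}^{2(1-1/r)}.
\]
Hence $\|w(t)\|_{L^2}^2\le(C_2t)^r$. Letting $r\to\infty$ gives $w=0$ for $t<1/C_2$, and by iteration on $[0,T]$. Finally, if $u,u'$ are the two flows, then $u(t,\cdot)^{-1}\circ u'(t,\cdot)$ is independent of $t$. Indeed, the periodic Lipschitz test functions $\psi\circ u(t,\cdot)^{-1}$ solve the transport equation of $v$, and so they are constant along $u'$. Therefore $u=u'$.
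\end{proof}

\begin{thebibliography}{99}

\bibitem{ARN} V.~Arnold, \emph{Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits}, Ann. Inst. Fourier \textbf{16} (1966).

\bibitem{DK} C.~De Lellis and H.~Kwon, \emph{On nonuniqueness of H\"older continuous globally dissipative Euler flows}, Anal. PDE \textbf{15} (2022).

\bibitem{DS1} C.~De Lellis and L.~Sz\'ekelyhidi Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. \textbf{170} (2009).

\bibitem{DS2} C.~De Lellis and L.~Sz\'ekelyhidi Jr., \emph{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. \textbf{195} (2010).

\bibitem{DS3} C.~De Lellis and L.~Sz\'ekelyhidi Jr., \emph{Dissipative continuous Euler flows}, Invent. Math. \textbf{193} (2013).

\bibitem{DR} J.~Duchon and R.~Robert, \emph{Inertial energy dissipation for weak solutions of incompressible Euler and Navier--Stokes equations}, Nonlinearity \textbf{13} (2000).

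\bibitem{EM} D.~G.~Ebin and J.~Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. \textbf{92} (1970).

\bibitem{EPP} A.~Enciso, J.~Pe\~nafiel-Tomico and D.~Peralta-Salas, \emph{Steady 3d Euler flows via a topology-preserving convex integration scheme}, preprint (2025).

\bibitem{FAR} D.~Faraco, \emph{Milton's conjecture on the regularity of solutions to isotropic equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{20} (2003).

\bibitem{GK} B.~Gebhard and J.~J.~Kolumb\'an, \emph{On bounded two-dimensional globally dissipative Euler flows}, SIAM J. Math. Anal. \textbf{54} (2022).

\bibitem{GT} A.~Guerra and R.~Tione, \emph{Regularity and compactness for critical points of degenerate polyconvex energies}, arXiv:2401.16315.

\bibitem{ISE1} P.~Isett, \emph{A proof of Onsager's conjecture}, Ann. of Math. \textbf{188} (2018).

\bibitem{ISE2} P.~Isett, \emph{Nonuniqueness and existence of continuous, globally dissipative Euler flows}, Arch. Ration. Mech. Anal. \textbf{244} (2022).

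\bibitem{KMS} B.~Kirchheim, S.~M\"uller and V.~\v Sver\'ak, \emph{Studying nonlinear pde by geometry in matrix space}, in: Geometric Analysis and Nonlinear Partial Differential Equations, Springer, 2003.

\bibitem{MS} S.~M\"uller and V.~\v Sver\'ak, \emph{Convex integration with constraints and applications to phase transitions and partial differential equations}, J. Eur. Math. Soc. \textbf{1} (1999).

\bibitem{SCH} V.~Scheffer, \emph{An inviscid flow with compact support in space-time}, J. Geom. Anal. \textbf{3} (1993).

\bibitem{SHN} A.~Shnirelman, \emph{On the nonuniqueness of weak solution of the Euler equation}, Comm. Pure Appl. Math. \textbf{50} (1997).

\bibitem{SW} L.~Sz\'ekelyhidi Jr. and E.~Wiedemann, \emph{Young measures generated by ideal incompressible fluid flows}, Arch. Ration. Mech. Anal. \textbf{206} (2012).

\bibitem{TIO} R.~Tione, \emph{Critical points of degenerate polyconvex energies}, arXiv:2203.12284.

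\bibitem{YUD} V.~I.~Yudovich, \emph{Non-stationary flow of an ideal incompressible liquid}, Zh. Vychisl. Mat. Mat. Fiz. \textbf{3} (1963).

\end{thebibliography}

\end{document}
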